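\documentclass[12pt, reqno, a4paper]{amsart}
\usepackage{amsfonts, amsmath, amsthm, amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\ra}{\rightarrow}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\Gtop}{\Gamma^{\mathrm{top}}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}
\title[The optimal exponent in mixed Hodge settings]{The optimal exponent for integral points in mixed Hodge settings}
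\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a smooth quasi-projective variety over a number field $K$ carrying an admissible variation of mixed Hodge structures with a $p$-adic \'etale realization. Let $d$ be the dimension of the image of the period mapping. We prove that, if the variation has a level structure and $S$ is a large enough finite set of places, the $S$-integral points of height at most $B$ lie in $O((\log B)^{d(|S|-1)})$ fibers of the period mapping. The split torus attains this exponent. For arbitrary $S$ and without a level structure, we obtain a power of $\log B$ to whose exponent the pure part of the variation contributes only a constant independent of $K$ and $S$. These results sharpen the bound $O_\varepsilon(B^\varepsilon)$ of Ellenberg--Lawrence--Venkatesh and Chiu.
\end{abstract}

\maketitle

\section{Introduction}

By the theorems of Siegel and Faltings \cite{Fal83}, a hyperbolic curve over a number field has finitely many $S$-integral points. The Lang--Vojta conjecture predicts the same for every variety with a quasi-finite pure period mapping. This is open in general, but Ellenberg--Lawrence--Venkatesh \cite{ELV23} showed that in the geometric case there are $O_\varepsilon(B^\varepsilon)$ such points of height at most $B$. Brunebarbe--Maculan \cite{BM24} extended this bound to varieties with large fundamental group, and Chiu \cite{Chiu22} extended it to fibers of mixed period mappings.

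In the mixed setting finiteness fails. The torus $\mb{G}_m^d$ has a finite mixed period mapping, and its number of $S$-integral points of height at most $B$ has order $(\log B)^{d(|S|-1)}$. We show that, given a level structure and for large $S$, no period image of dimension $d$ has more points than this.

\subsection{The optimal exponent}\label{setup}
Let $K\subset\CC$ be a number field and let $p$ be a prime. Let $X$ be a smooth geometrically irreducible locally closed subvariety of a projective space over $K$. Let $\mc{L}$ be a local system of free $\ZZ$-modules of rank $r$ on $X(\CC)$ underlying an admissible graded-polarized variation of mixed Hodge structures.

We assume that $\mc{L}$ has an \emph{\'etale realization}. This consists of a finite set $S_0$ of places, containing those above $p$ and $\infty$, a smooth model $\mc{X}$ of $X$ over $\mc{O}_{K,S_0}$, and a continuous representation
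$$\varrho:\pi_1(\mc{X})\ra \GL_r(\ZZ_p)$$
of the \'etale fundamental group which induces $\mc{L}\otimes\ZZ_p$ on $X(\CC)$. For a quasi-projective morphism $\pi$, the sheaf $R^i\pi_!\ZZ$ modulo torsion is of this kind on a dense open subset of the base. That is the situation of \cite[Theorem 1.1]{Chiu22}.

Let $\Gtop\subset\GL_r(\ZZ)$ be the monodromy group, and let $\Phi:X(\CC)\ra\Gtop\backslash\mc{D}$ be the mixed period mapping. Put $d:=\dim\Phi(X)$. For a finite set of places $S\supset S_0$ and for $B\geq 3$, let $N_S(B)$ be the least number of geometrically irreducible $K$-subvarieties of $X$, each contained in a fiber of $\Phi$, that cover the points of $\mc{X}(\mc{O}_{K,S})$ of height at most $B$. Chiu's theorem states that $N_S(B)=O_\varepsilon(B^\varepsilon)$. Our implied constants may depend on everything except $B$.

We say that $\mc{L}$ has a \emph{level structure} if the image of $\varrho$ is a pro-$p$ group and $\Gtop$ is neat, i.e. the eigenvalues of each of its elements generate a torsion-free group. This holds if $\varrho$ is trivial modulo $p^2$, so it always holds on a finite \'etale cover.

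\begin{thm}\label{optimal}
Suppose $\mc{L}$ has a level structure. There is a finite set of places $S_1\supset S_0$ such that, for every finite $S\supset S_1$,
$$N_S(B)=O\big((\log B)^{d(|S|-1)}\big).$$
Unless $\Gtop$ is unipotent and isomorphic to $\ZZ^d$, the exponent can be replaced by $(d-1)|S|+c_X$, where $c_X$ is independent of $S$.
\end{thm}

The exponent $d(|S|-1)$ is optimal for every $K$ and $d$. Indeed, take $p=2$ and $X=\mb{G}_m^d$, and let $\mc{L}$ be the sum of the Kummer variations of the $d$ coordinates. Then $\mc{L}$ has a level structure and $\Phi$ is finite, so $N_S(B)\asymp(\log B)^{d(|S|-1)}$ by Dirichlet's unit theorem.

The next theorem holds for every $S$ and needs no level structure. Let $e$ be the largest value of $\dim\Phi(W)$, where $W$ runs over the irreducible subvarieties of $X_\CC$ on which the period mapping of the weight-graded variation is constant. Thus $e=0$ if the variation is pure. Let $\mc{G}_S$ be the Galois group of the maximal pro-$p$ extension of $K$ unramified outside $S$, and let $s(K,S)$ be its minimal number of topological generators.

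\begin{thm}\label{general}
There is a constant $\kappa$, depending only on $d$ and $r$, such that for every finite $S\supset S_0$,
$$N_S(B)=O\big((\log B)^{es+\kappa}\big).$$
Here $s=s(K,S)$ if $\mc{L}$ has a level structure. In general, $s$ is the maximum of $s(F,S)$ over the finitely many extensions $F/K$ of degree at most $p^{2r^2}$ that are unramified outside $S$. In particular, for a pure variation the exponent is independent of $K$ and $S$.
\end{thm}

Products of $\mb{G}_m^e$ with pure examples show that the coefficient $e$ cannot be lowered.

We do not prove that $\kappa=0$ is allowed in the pure case, which would be the conjectured finiteness. We also do not obtain the exponent of Theorem \ref{optimal} for small $S$, or without a level structure. Removing the level structure appears to be hard: the universal Weierstrass curve would then bound the rank of an elliptic curve over $\QQ$ linearly in its number of bad primes.

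\subsection{Rational points and pro-$p$ towers}
Both theorems come from a statement that involves no Hodge theory. Let $Z\subset\mb{A}^M_K$ be a geometrically irreducible closed subvariety, and let $\varrho:\pi_1(Z)\ra\Pi$ be a continuous homomorphism to a pro-$p$ group. For an irreducible closed $V\subset Z_{\ol{K}}$ with smooth locus $V^{\sm}$, let $\Gamma_V$ be the image in $\Pi$ of the geometric fundamental group of $V^{\sm}$. A point $x\in Z(K)$ gives a homomorphism $\varrho_x:G_K\ra\Pi$ from the absolute Galois group. Both $\Gamma_V$ and $\varrho_x$ are defined up to conjugation. We write $\hgt$ for the absolute logarithmic height.

\begin{thm}\label{tower}
Fix $a\geq1$ and $d\geq0$. Let $h$ be an integer that is large in terms of $a,d,M,K,p$, and also $r$ in part \textup{(2)}. Let $V\subset Z_{\ol{K}}$ be irreducible and closed, of dimension at most $d$ and degree at most $h^a$. Let $\Sigma$ be a set of $K$-points of $V$ with $\hgt\leq h$.
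\begin{enumerate}
\item Suppose $\varrho_x$ is unramified outside $S$ for all $x\in\Sigma$, and let $s=s(K,S)$. Then $\Sigma$ is covered by at most $h^c(Ch)^{ds}$ geometrically irreducible closed $K$-subvarieties $W$ of degree at most $h^c$ with $\Gamma_W$ finite. Here $c=c(a,d)$ and $C=C(d,K,p)$.
\item Suppose $\Pi\subset\GL_r(\ZZ_p)$, and all $\varrho_x$ with $x\in\Sigma$ have the same character. Then $\Sigma$ is covered by at most $h^c$ geometrically irreducible closed $K$-subvarieties $W$ of degree at most $h^c$ with $\Gamma_W$ virtually unipotent. Here $c=c(a,d,r)$.
\end{enumerate}
\end{thm}

As in \cite{ELV23, BM24, Chiu22}, we lift points to twists of an \'etale cover, find an auxiliary hypersurface, and use induction on the dimension. The closest earlier work is Chiu's recent paper \cite{Chiu26}, which uses covers of degree about $(\log B)^{\dim X}$. For proper $X$, it covers the points by polylogarithmically many subvarieties of smaller dimension, assuming a height comparison on the twists and a bound for their number. We need no height comparison, because we let the degree of the auxiliary function tend to infinity while the cover stays fixed. The inequality of Waldschmidt and Skoda then returns a hypersurface of small degree, as it does in transcendence theory.

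Taking a cover of degree $h^m$ in each dimension $m$ would give the coefficient $d(d+1)/2$ of $s$. To get the optimal coefficient $d$, we go up the tower only until the first level at which an auxiliary function is available. At the previous level, all subvarieties outside a hypersurface of controlled degree have large degree, and this pays for the twists. The geometric lemma behind this uses differentiation at a general point, an idea of Ein--K\"uchle--Lazarsfeld \cite{EKL95}. It is related to the volume inequalities of Ambro--Ito \cite{AI20}.

Part (2) will be combined with Faltings's finiteness lemma, whose use for integral points we take from Lawrence--Venkatesh \cite{LV20}. Its proof uses covers attached to open subgroups containing a small Galois image, as in Cadoret--Tamagawa \cite{CT12}.

\section{Reduction of Theorems \ref{optimal} and \ref{general} to Theorem \ref{tower}}

We use the notation of Section \ref{setup}. By Bakker--Brunebarbe--Tsimerman \cite[Theorem 1.1 and the paragraph after it]{BBT23}, the mapping $\Phi$ is the composite of a dominant algebraic morphism $f:X_\CC\ra\Omega$ and a closed immersion. Thus $d=\dim\Omega$. By the monodromy on an irreducible subvariety we mean the monodromy on its smooth locus.

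\subsection{Lemmas on period mappings}

\begin{lemma}\label{hodge}
Let $W\subset X_\CC$ be an irreducible subvariety. Then $\Phi$ is constant on $W$ if and only if the monodromy on $W$ is finite. If the monodromy on $W$ is virtually unipotent, then $\dim\Phi(W)\leq e$.
\end{lemma}

\begin{proof}
An admissible variation with trivial monodromy is constant \cite[Theorem 7.12]{BZ}. Passing to a finite cover, we see that finite monodromy makes $\Phi$ constant. Conversely, if $\Phi$ is constant on $W$, the monodromy fixes a point of $\mc{D}$, and stabilizers in $\Gtop$ are finite.

The monodromy of the weight-graded variation is semisimple \cite[Theorem 7.25]{Sch73}. If it is also virtually unipotent then it is finite, so the graded period mapping is constant on $W$.
\end{proof}

\begin{lemma}\label{quotient}
The set $X(K)$ is covered by finitely many geometrically irreducible locally closed $K$-subvarieties $U$, each with a smooth surjective $K$-morphism $q:U\ra Z$ to a smooth affine variety, such that:
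\begin{enumerate}
\item The fibers of $q$ are geometrically irreducible, and $f|_U$ is the composite of $q$ with a quasi-finite morphism $Z_\CC\ra\Omega$.
\item If $\mc{L}$ has a level structure, then $\varrho|_{\pi_1(U)}$ factors through $\pi_1(Z)$. In this case an irreducible closed $W\subset Z_{\ol{K}}$ is a point if $\Gamma_W$ is finite, and has dimension at most $e$ if $\Gamma_W$ is virtually unipotent.
\end{enumerate}
\end{lemma}

\begin{proof}
An irreducible $K$-variety with dense $K$-points is geometrically irreducible. By Noetherian induction, it is therefore enough to find one $U$ that is open and dense in a given geometrically irreducible $K$-subvariety $X'\subset X$.

For general $x\in X'(\CC)$, let $F_x$ be the irreducible component through $x$ of the fiber of $f|_{X'}$. By Lemma \ref{hodge}, it is the largest irreducible subvariety of $X'_\CC$ through $x$ with finite monodromy. Finiteness of monodromy can be read from $\varrho$, so it is preserved by $\Aut(\CC/K)$. Hence the rational map $x\mapsto[\ol{F_x}]$ to the Chow variety is invariant under $\Aut(\CC/K)$, and is defined over $K$.

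Restrict this map to suitable dense $K$-open subsets of its source and image. We obtain a smooth surjection $q:U\ra Z$ with geometrically irreducible fibers and with $Z$ smooth and affine. We may also arrange that $q$ has a relative normal crossings compactification, so that it is a topological fiber bundle over $\CC$.

The morphism $f$ is constant on the general fiber of $q$, hence on every fiber. It therefore factors through a generically finite morphism $Z_\CC\ra\Omega$. The locus where this morphism is not quasi-finite is the union of the curves whose preimage in $U_\CC$ has finite monodromy. It is a proper closed subset invariant under $\Aut(\CC/K)$, so we may remove it. This proves (1).

The kernel of the surjection $\pi_1(U)\ra\pi_1(Z)$ is the image of the fundamental group of a geometric fiber. The monodromy on that fiber is finite, hence trivial when $\Gtop$ is neat. So $\varrho$ descends. The last assertion follows from Lemma \ref{hodge} applied to $q^{-1}(W^{\sm})$.
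\end{proof}

\subsection{Lemmas on Galois groups}

\begin{lemma}\label{characters}
The representations $\varrho_x$ with $x\in\mc{X}(\mc{O}_{K,S})$ have only finitely many characters.
\end{lemma}

\begin{proof}
By Faltings's lemma \cite[proof of Satz 5]{Fal83}, there is a finite set of primes $v\notin S$ whose Frobenius traces determine the character of any representation $G_K\ra\GL_r(\ZZ_p)$ unramified outside $S$. The Frobenius trace of $\varrho_x$ at $v$ depends only on the reduction of $x$ modulo $v$.
\end{proof}

\begin{lemma}\label{generators}
We have $s(K,S)\leq|S|$ for all $S$ containing a suitable finite set.
\end{lemma}

\begin{proof}
The number $s(K,S)$ is the dimension of $\Hom(\mc{G}_S,\mb{F}_p)$. If $\mu_p\subset K$ and $\mc{O}_{K,S}$ is principal, Kummer theory identifies this space with $\mc{O}_{K,S}^\times\otimes\mb{F}_p$, which has dimension $|S|$.

In general, adding a prime $v\nmid p$ to $S$ increases $s(K,S)$ by at most $\dim\Hom(\mc{O}_v^\times,\mb{F}_p)$. This is at most $1$, and it is $0$ unless $Nv\equiv1\pmod p$. If $\mu_p\not\subset K$, infinitely many $v$ contribute $0$, and the lemma follows.
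\end{proof}

\subsection{Reduction of Theorem \ref{general}}\label{reduce general}
For each $q:U\ra Z$ in Lemma \ref{quotient}, fix a closed embedding of $Z$ in an affine space. Let $\Sigma_Z\subset Z(K)$ be the image of the $S$-integral points that lie in $U$, and let $\Sigma_Z(h)$ be its subset of points with $\hgt\leq h$. Points of height at most $B$ are mapped into $\Sigma_Z(h)$ for some integer $h=O(\log B)$. Covering them by fibers of $q$, we get
\begin{equation}\label{count on Z}
N_S(B)\leq\sum_Z|\Sigma_Z(h)|.
\end{equation}

Suppose first that $\mc{L}$ has a level structure. By Lemma \ref{characters} and Theorem \ref{tower}(2), the set $\Sigma_Z(h)$ is covered by $O(h^{c_1})$ subvarieties of degree at most $h^{c_1}$ with virtually unipotent monodromy, where $c_1=c_1(d,r)$. They have dimension at most $e$, by Lemma \ref{quotient}. By that lemma and Theorem \ref{tower}(1), each of them contains $O(h^{es+c_2})$ points of $\Sigma_Z(h)$, uniformly, where $c_2=c_2(d,r)$. This proves the theorem in this case.

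In general, let $\mc{X}'\ra\mc{X}$ be the finite \'etale cover defined by the kernel of $\varrho$ modulo $p^2$. Its degree is at most $p^{2r^2}$. An $S$-integral point of height at most $B$ lifts to an integral point of height $B^{O(1)}$ over one of the fields $F$ in the statement. The lift lies on a geometrically connected component of $\mc{X}'_F$. On this component the variation has a level structure, and $d,e,r$ are unchanged. So $\Phi$ takes $O((\log B)^{es+\kappa})$ values on our points. The fibers of $Z_\CC\ra\Omega$ have bounded cardinality, so the points lie in $O((\log B)^{es+\kappa})$ fibers of the morphisms $q$. \qed

\subsection{Reduction of Theorem \ref{optimal}}
If $d=0$, then $N_S(B)\leq1$ and $\Gtop$ is trivial. Suppose $d\geq1$, and take $S$ so large that $s:=s(K,S)\leq|S|$.

Fix one of the varieties $Z$, and assume $\Sigma_Z\neq\emptyset$. Call $Z$ \emph{small} if
$$|\Sigma_Z(h)|=O(h^{(d-1)|S|+c_X}),$$
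where $c_X$ is a sufficiently large constant independent of $S$. By Theorem \ref{tower}(1), a subvariety of $Z$ of dimension less than $d$ and degree at most $h^a$ contains $O(h^{(d-1)s+c})$ points of $\Sigma_Z(h)$, uniformly, with $c=c(a,d)$. Consequently $Z$ is small in each of the following cases.
\begin{itemize}
\item $\dim Z<d$, or $\Sigma_Z$ is not Zariski dense in $Z$.
\item $\Gamma_Z$ is not virtually unipotent. Then the $O(h^{c_1})$ subvarieties of Section \ref{reduce general} are different from $Z$.
\item A smooth compactification of $Z$ has a non-zero Albanese variety $A$. By the Mordell--Weil theorem, the image of $\Sigma_Z(h)$ in $A$ has $O(h^{\rk A(K)/2})$ elements. The fibers of $Z\ra A$ have bounded degree and dimension less than $d$.
\end{itemize}
Assume that none of these cases occurs. We show that $|\Sigma_Z(h)|=O(h^{d(s-1)})$, and that $\Gtop$ is unipotent and isomorphic to $\ZZ^d$. By \eqref{count on Z} this proves the theorem, because $(d-1)|S|+c_X\leq d(|S|-1)$ once $|S|\geq c_X+d$.

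\medskip\noindent\emph{A morphism to a torus.}
By neatness, the topological monodromy group $\Gtop_Z$ on $Z$ is unipotent. Let $\mathbf{N}$ be its Zariski closure over $\QQ$, and let $\mf{n}$ be the Lie algebra of $\mathbf{N}_{\QQ_p}$. Since $A=0$,
$$H^1(Z(\CC),\ZZ)=\mc{O}(Z_{\ol{K}})^\times/\ol{K}^\times.$$
Let $\Lambda:=\Hom(\Gtop_Z,\ZZ)$, a saturated subgroup of this group. By Mal'cev's theorem, $\Lambda\otimes\QQ=\Hom(\mathbf{N},\mb{G}_a)$. Since $\varrho(\pi_1(Z))$ normalizes $\mathbf{N}_{\QQ_p}$, the subspace $\Lambda\otimes\QQ_p$ of $H^1(Z_{\ol{K}},\QQ_p)$ is Galois stable. So $\Lambda$ is a Galois stable group of units modulo constants.

Let $T$ be the $K$-torus with character group $\Lambda$, and fix $x_0\in\Sigma_Z$. Normalizing the units at $x_0$ gives a $K$-morphism $\alpha:Z\ra T$ with $\alpha(x_0)=1$. It identifies $\mf{n}/[\mf{n},\mf{n}]$ with the rational Tate module $V_pT$.

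The morphism $\alpha$ is quasi-finite. Otherwise it contracts an irreducible curve $E\subset Z_{\ol{K}}$. Let $\mf{n}_E$ be the Lie algebra of the Zariski closure of $\Gamma_E$. It lies in $[\mf{n},\mf{n}]$, and it is non-zero by Lemma \ref{quotient}. Choose a number field $F$ that splits $T$ and over which $E$ and a point of $E^{\sm}$ are defined. Through this point $G_F$ acts on $\mf{n}$ and preserves $\mf{n}_E$. It acts on $\mf{n}/[\mf{n},\mf{n}]$ by the cyclotomic character. So the eigenvalues of a Frobenius element at $v\nmid p$ on $[\mf{n},\mf{n}]$ are $(Nv)^i$ with $i\geq2$. But the non-zero space $\mf{n}_E/[\mf{n}_E,\mf{n}_E]$ is a quotient of $H_1(E^{\sm},\QQ_p)$. On that space the eigenvalues have absolute value $(Nv)^{1/2}$ or $Nv$ for almost all $v$, by Weil's theorem. This is a contradiction.

\medskip\noindent\emph{Counting points on the torus.}
Let $\Theta\subset T(K)$ be the group generated by $\alpha(\Sigma_Z)$. For $x\in\Sigma_Z$, the Kummer class of $\alpha(x)$ in $H^1(G_K,V_pT)$ is represented by the image of the cocycle
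$$\sigma\longmapsto\varrho_x(\sigma)\varrho_{x_0}(\sigma)^{-1}\in\Gamma_Z.$$
This cocycle and the action on $V_pT$ both factor through $\mc{G}_S$. So the Kummer map sends $\Theta$ into $H^1(\mc{G}_S,V_pT)$.

Let $K'$ split $T$. An element of $K'^\times$ whose class in $H^1(G_{K'},\QQ_p(1))$ is unramified outside $S$ is an $S$-unit. Hence $\Theta\subset\Hom(\Lambda,\mc{O}_{K',S}^\times)$. It follows that $\Theta$ is finitely generated, and that the Kummer map is injective on $\Theta\otimes\QQ_p$. A cocycle on $\mc{G}_S$ is determined by its values on $s$ generators. The coboundaries have dimension $\dim T$, because $V_pT$ has no non-zero invariants. Therefore
$$\rk\Theta\leq(s-1)\dim T.$$

Laurent's theorem \cite{Lau84} says that an irreducible closed subvariety of a torus in which the points of a finitely generated group are dense is a coset of a subtorus. It applies to the closure of $\alpha(Z)$. No non-trivial character of $T$ is constant on $Z$, so this closure is $T$. Thus $\dim T=d$. The group $\Theta$ has $O(h^{\rk\Theta})$ elements of logarithmic height $O(h)$, and $\alpha$ is quasi-finite. Hence $|\Sigma_Z(h)|=O(h^{d(s-1)})$.

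\medskip\noindent\emph{The monodromy group.}
The map $H^2(T(\CC),\QQ)\ra H^2(Z(\CC),\QQ)$ is injective, since $\alpha$ is dominant and a non-zero logarithmic form has a non-zero class \cite[Corollaire 3.2.14]{Del71}. So the cup product
$$\textstyle\bigwedge^2H^1(\Gtop_Z,\QQ)\ra H^2(\Gtop_Z,\QQ)$$
is injective. Its kernel is dual to the second graded piece of the lower central series, tensored with $\QQ$. Hence $\mathbf{N}$ is abelian, of dimension $d$.

Since $\Gtop$ acts freely on $\mc{D}$, the local system $\mc{L}$ comes from $\Omega$. Both $U_\CC$ and $X_\CC$ dominate $\Omega$, so their monodromy groups have finite index in that of $\Omega^{\sm}$. Thus $\Gtop_Z$ has finite index in $\Gtop$. By neatness $\Gtop$ is unipotent. It is then a lattice in $\mathbf{N}$, so it is isomorphic to $\ZZ^d$. \qed

\begin{remark}
Theorem \ref{tower} also applies when no \'etale realization is given. Suppose only that $\mc{L}/p\mc{L}$ is constant. Let $\Gamma^{(p)}$ be the maximal pro-$p$ quotient of $\pi_1(X_{\ol{K}})$. Enlarge $K$ and $S_0$ so that $\mc{X}$ has a section and a relative normal crossings compactification, and so that $G_K$ acts trivially on $H^1(X_{\ol{K}},\mb{F}_p)$. Then $G_K$ acts on $\Gamma^{(p)}$ through a pro-$p$ group, and \cite[XIII, 4.3 and 4.4]{SGA1} gives a homomorphism $\pi_1(\mc{X})\ra\Gamma^{(p)}\rtimes\mc{G}_{S_0}$. Apply Theorem \ref{tower}(1) to the members of an affine open cover. We get $N_S(B)=O((\log B)^{s(K,S)\dim X+c})$, where $c$ depends only on $\dim X$.
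\end{remark}

\section{Proof of Theorem \ref{tower}}

In this section $c$ denotes a constant depending only on $a$ and $d$, and on $r$ in Section \ref{part two}. Its value may change from line to line. Each statement is proved for every $a$ and for all $h$ that are large in the sense of Theorem \ref{tower}. In particular, constant factors depending on $K,M,p$ are absorbed in $h^c$. All subvarieties of $Z$ considered have dimension at most $d$. Put
$$\tau_0:=2^{d+5}[K:\QQ]\,h,\qquad\tau:=4^d\,d!\,\tau_0.$$

\subsection{Projections and covers}\label{projections}
Let $V\subset Z_{\ol{K}}$ be irreducible and closed, of dimension $m\geq1$ and degree $\delta$, with projective closure $\ol{V}$. We can choose linear forms $z_1,\dots,z_m,y$ with integer coefficients in $[0,\delta^2]$ such that
\begin{itemize}
\item $z=(z_1,\dots,z_m)$ extends to a finite linear projection $\ol{V}\ra\mb{P}^m$ of degree $\delta$;
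\item $y$ separates the points of a general fiber of $z$.
\end{itemize}
Indeed, when the forms are chosen one at a time, each has to avoid at most $\delta^2$ proper linear subspaces. Let $Q(z,y)$ be the minimal polynomial of $y$. It is monic in $y$ and has total degree $\delta$. Let $g(z)$ be its discriminant in $y$. Then $\deg g<\delta^2$, and $V$ is finite \'etale over $\{g\neq0\}\subset\mb{A}^m$.

\begin{lemma}\label{strata}
The $K$-points of an irreducible closed $V\subset Z_{\ol{K}}$ of degree at most $h^a$ are covered by the smooth loci of at most $h^c$ geometrically irreducible closed $K$-subvarieties, contained in $V$ and of degree at most $h^c$.
\end{lemma}

\begin{proof}
This is clear in dimension $0$. If $V$ is not defined over $K$, its $K$-points lie in its intersection with a different conjugate. If $V$ is defined over $K$, its singular points lie in $\{g(z)=0\}$. In both cases we conclude by B\'ezout's inequality and induction on the dimension.
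\end{proof}

By a \emph{cover} of $V$ we mean the connected finite \'etale cover $Y\ra V^{\sm}$ over $\ol{K}$ attached to an open subgroup of $\Gamma_V$. Since $\Gamma_V$ is pro-$p$, it is a tower of cyclic covers of degree $p$. If $V$ is defined over $K$, a \emph{$K$-cover} is a finite \'etale cover of $V^{\sm}$ over $K$ that becomes a cover over $\ol{K}$. For an irreducible closed $W\subset Y_{\ol{K}}$, let $\deg W$ be the degree of the closure of its image in $\mb{P}^M$, multiplied by the degree of $W$ over that image.

A \emph{triple} $(V,Y,\Sigma)$ consists of a geometrically irreducible closed $K$-subvariety $V\subset Z$, a $K$-cover $Y$ of $V$, and a non-empty set $\Sigma\subset Y(K)$ whose images in $V$ have $\hgt\leq h$. The set $\Sigma$ is finite. Define
$$P(Y,\Sigma):=\max_W\frac{\tau^{\dim W}}{\deg W},$$
where $W$ runs over the irreducible closed subvarieties of $Y_{\ol{K}}$ that meet $\Sigma$. We have $1\leq P(Y,\Sigma)\leq\tau^d$.

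\begin{lemma}\label{cut}
Let $(V,Y,\Sigma)$ be a triple with $\deg Y\leq h^a$. Suppose a polynomial on $\mb{A}^M_{\ol{K}}$ of degree at most $h^a$ vanishes on the image of $\Sigma$ but not on $V$. Then there are at most $h^c$ triples $(V',Y',\Sigma')$ with
$$\dim V'<\dim V,\qquad\deg Y'\leq h^c,\qquad P(Y',\Sigma')\leq P(Y,\Sigma),$$
such that the image of $\Sigma$ in $Z$ is the union of the images of the sets $\Sigma'$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{strata} to the components of the hypersurface section of $V$, and let $V'$ be one of the resulting subvarieties. Let $Y''$ be a connected component of the restriction of $Y$ to $(V')^{\sm}\cap V^{\sm}$ such that $\Sigma':=\Sigma\cap Y''$ is non-empty. It has a $K$-point, so it is geometrically connected. There are at most $h^c$ pairs $(V',Y'')$.

The geometric fundamental group of $(V')^{\sm}\cap V^{\sm}$ acts on the fibers of $Y''$ through its image in $\Pi$. This image is $\Gamma_{V'}$, because the group surjects onto the geometric fundamental group of $(V')^{\sm}$. So $Y''$ extends to a $K$-cover $Y'$ of $V'$, of degree at most $h^c$. If an irreducible closed $W'\subset Y'_{\ol{K}}$ meets $\Sigma'$, then the closure of $W'\cap Y''_{\ol{K}}$ in $Y_{\ol{K}}$ meets $\Sigma$ and has the same dimension and degree. This gives the inequality for $P$.
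\end{proof}

Let $Y$ be a cover of $V$, and let $\ol{Y}$ be the normalization of $\ol{V}$ in its function field. Put $A_k:=H^0(\ol{Y},\mc{O}(k))$, where $\mc{O}(1)$ is pulled back from $\mb{P}^M$. We regard $A_k$ as the space of rational functions whose poles are bounded by $k$ times the divisor at infinity.

We call $Y$ \emph{wide} if there is an integer $k\geq1$ such that, at every point of $Y(\ol{K})$, some non-zero element of $A_k$ vanishes to order at least $\tau_0k$. A $K$-cover is called wide if it is wide over $\ol{K}$.

\subsection{Covers that are not wide}

\begin{lemma}\label{narrow}
Let $Y$ be a cover of $V$, of dimension $m\geq1$, that is not wide. Then $\deg Y\leq\tau^m$. Moreover, there is a polynomial $G$ of degree at most $h^c$, not identically zero on $V$, such that
\begin{equation}\label{degree inequality}
\frac{\tau^{\dim W}}{\deg W}\leq\frac{\tau^m}{\deg Y}
\end{equation}
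for every irreducible closed $W\subset Y$ on which $G$ is not identically zero.
\end{lemma}

\begin{proof}
Put $D:=\deg Y$ and $k:=2D^2$. The projection $z$ gives a finite morphism $\ol{Y}\ra\mb{P}^m$ of degree $D$. It is \'etale away from $\{g=0\}$ and the hyperplane at infinity.

\medskip\noindent\emph{Step 1: dimension estimates.}
Let $\mu:\widetilde{Y}\ra\mb{P}^m$ be the composite with a resolution of $\ol{Y}$. By Koll\'ar's vanishing theorem \cite[Theorem 2.1]{Kol86}, we have $H^i(\mb{P}^m,(\mu_*\omega_{\widetilde{Y}})(j))=0$ for $i,j>0$. By Castelnuovo--Mumford regularity, the sheaf
$$\mu_*\omega_{\widetilde{Y}/\mb{P}^m}=(\mu_*\omega_{\widetilde{Y}})(m+1)$$
is globally generated. It has rank $D$. Its sections are rational functions on $\ol{Y}$ with poles bounded by the ramification divisor. Multiplying them by $g$, we find $D$ elements of $A_{D^2}$ that are linearly independent over $\ol{K}(z)$. Multiplying these by polynomials in $z$ of degree at most $k/2$, we get
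\begin{equation}\label{lower}
\dim A_k\geq D(k/2)^m/m!.
\end{equation}

For a reduced closed $W\subset\ol{Y}$ of pure dimension $j$, the space of restrictions satisfies
\begin{equation}\label{upper}
\dim(A_k|_W)\leq(k+1)^j\deg W.
\end{equation}
This is clear for $j=0$. For $j\geq1$, take $k+1$ general hyperplane sections of $W$. They are generically reduced and have no common components. Comparing degrees on each component of $W$ shows that an element of $A_k$ vanishing on all of them vanishes on $W$. So \eqref{upper} follows by induction on $j$.

\medskip\noindent\emph{Step 2: the polynomial $G$.}
Let $f_1,\dots,f_n$ be a basis of $A_k$, and write $\partial_i=\partial/\partial z_i$. Since $Y$ is not wide, there is a point at which $A_k$ injects into the jets of order less than $\tau_0k$. This is an open condition. So the rows $(\partial^\beta f_1,\dots,\partial^\beta f_n)$ with $|\beta|<\tau_0k$ have rank $n$ over the function field. Choose $\beta_1,\dots,\beta_n$ among these multi-indices so that, for each $t$, the chosen rows with $|\beta_i|<t$ form a basis of the span of all rows with $|\beta|<t$. Put
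$$G:=g\cdot\mathrm{Norm}_{\ol{K}(Y)/\ol{K}(z)}\det\big(g^{|\beta_i|}\partial^{\beta_i}f_l\big)_{i,l}.$$

The vector field $g\partial_i$ is logarithmic along $\{g=0\}$, and $\partial_i$ is logarithmic along the hyperplane at infinity. Logarithmic vector fields lift to logarithmic vector fields at the generic points of the ramification divisor. So $g\partial_i$ maps $A_l$ into $A_{l+\deg g}$ for every $l$. By induction on $|\beta|$, the operator $g^{|\beta|}\partial^\beta$ maps $A_k$ into $A_{k+|\beta|\deg g}$. Hence $G$ is a non-zero polynomial in $z$, and
\begin{equation}\label{degree G}
\deg G\leq D^2+Dn(k+\tau_0kD^2),\qquad n\leq D(k+1)^m.
\end{equation}
On $\{G\neq0\}$, the map from $A_k$ to the jets of any given order has constant rank.

\medskip\noindent\emph{Step 3: leading forms.}
Let $W$ be as in the statement, of dimension $j$. Choose a smooth point $w$ of $W$ with $G(w)\neq0$. Let $I$ be the graded space spanned by the leading forms at $w$ of the elements of $A_k$, in the coordinates $z-z(w)$. Then $\dim I=n$, and $I$ lies in degrees less than $\tau_0k$.

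We claim that $I$ is stable under each $\partial_i$. Let $\phi\in A_k$ have a leading form $F$ of degree $t\geq1$. By constancy of rank, $\phi$ belongs to a holomorphic family $\phi_u\in A_k\otimes\CC$, indexed by the points $u\in Y(\CC)$ near $w$, such that $\phi_u$ vanishes to order at least $t$ at $u$. Thus $(\partial^\beta\phi_u)(u)=0$ for $|\beta|<t$. Let $\psi\in A_k\otimes\CC$ be the derivative of $\phi_u$ in the $i$-th coordinate of $u$, at $u=w$. Differentiating the identity gives
$$(\partial^\beta\psi)(w)=-(\partial^\beta\partial_i\phi)(w)\qquad(|\beta|<t).$$
So $\partial_iF$ is either zero or the leading form of $-\psi$. This proves the claim.

Choose linear coordinates $(u,v)$ such that the tangent space $T_wW$ is $\{v=0\}$. An element $F\in I$ is determined by the restrictions $(\partial_v^\beta F)|_{v=0}$ with $|\beta|<\tau_0k$. There are at most $(\tau_0k)^{m-j}$ of these, and by the claim they lie in $I|_{T_wW}$. A non-zero homogeneous element of $I|_{T_wW}$ is the leading form of an element of $A_k|_W$. Hence $\dim(I|_{T_wW})\leq\dim(A_k|_W)$. By \eqref{lower} and \eqref{upper},
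$$D(k/2)^m/m!\leq(\tau_0k)^{m-j}(2k)^j\deg W.$$
For $j<m$ this gives $D\leq\tau^{m-j}\deg W$, which is \eqref{degree inequality}. For $j=m$ there is nothing to prove.

Taking $W$ to be a point gives $D\leq\tau^m$. Then \eqref{degree G} gives $\deg G\leq h^c$.
\end{proof}

\subsection{Rational points on wide covers}
We use the inequality of Waldschmidt and Skoda; see \cite[Section 10.1.A]{Laz04}. It states that if a non-zero polynomial of degree $b$ vanishes to order at least $t$ at each point of a finite subset of $\CC^m$, then some non-zero polynomial of degree at most $mb/t$ vanishes on that subset.

\begin{lemma}\label{wide}
Let $(V,Y,\Sigma)$ be a triple such that $m:=\dim V\geq1$, $\deg Y\leq h^a$, and $Y$ is wide. Then some polynomial of degree at most $h^c$ vanishes on the image of $\Sigma$ but not on $V$.
\end{lemma}

\begin{proof}
Use $z,y,Q,g,\delta$ from Section \ref{projections}, and put $D:=\deg Y$. The points $(z(x),y(x))$ with $x\in\Sigma$ have $\hgt\leq2h$. For each place $v$, let $|\cdot|_v$ extend the standard absolute value of $\QQ$, and put $n_v:=[K_v:\QQ_v]/[K:\QQ]$.

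\medskip\noindent\emph{Step 1: the height of $Q$.}
We argue as in \cite[Theorem 4]{Hea02}. Consider the space of polynomials in $(z,y)$ of degree at most $\delta$ that vanish on $\Sigma$. If it contains a polynomial not proportional to $Q$, we are done. Otherwise Cramer's rule shows that the coefficients of $Q$ have $\hgt\leq h^c$. After multiplying $y$ by a common denominator, we may assume that $Q$ is monic in $y$ with coefficients in $\mc{O}_K$, still with $\hgt\leq h^c$.

Our final polynomial will have $g$ as a factor. So we may discard the points of $\Sigma$ at which $g$ vanishes.

\medskip\noindent\emph{Step 2: radii of splitting.}
Let $x\in\Sigma$ and $\zeta:=z(x)$. We show that, for each place $v$, the map $z:Y\ra\mb{A}^m$ splits into $D$ analytic sheets over the open polydisc in $\CC_v^m$ with center $\zeta$ and some radius $r_v\leq1$, where
\begin{equation}\label{radii}
\sum_vn_v\log(1/r_v)\leq h^c.
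\end{equation}
Estimates of this kind go back to Dwork--Robba \cite{DR79}. In our case there is a direct proof.

If $v$ is archimedean, then $|g(\zeta)|_v\geq\exp(-h^c)$, and the partial derivatives of $g$ are at most $\exp(h^c)$ on the unit polydisc around $\zeta$. So $g$ has no zero on a polydisc of radius $r_v\geq\exp(-h^c)$, and $Y$ splits over it.

Let $v$ be finite. Choose $H\in K$ with $|H|_v=\max(1,|\zeta|_v)$. The polynomial $H^{-\delta}Q(\zeta+Hw,Hu)$ has $v$-integral coefficients and is monic in $u$. Its discriminant at $w=0$ is $\gamma_v:=g(\zeta)H^{-\delta(\delta-1)}$. At each root for $w=0$, its $u$-derivative has absolute value at least $|\gamma_v|_v$. By Hensel's lemma in the Tate algebra, $V$ splits over every closed polydisc around $\zeta$ of radius less than $|\gamma_v|_v^2$, and $g$ has no zero there.

Over each of these sheets, $Y$ is a tower of $l$ cyclic \'etale covers of degree $p$, where $p^l=D/\delta$. The Tate algebra is factorial, so a cyclic \'etale cover of degree $p$ of a closed polydisc is given by a $p$-th root of a unit $u$. We may assume $u(\zeta)=1$, and then $\|u-1\|<1$. After the radius is multiplied by $|p|_v^2$, we have $\|u-1\|<|p|_v^2$, and the binomial series for $u^{1/p}$ converges. So we can take
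$$r_v=|\gamma_v|_v^2\,|p|_v^{2l}.$$
The finite places contribute at most $2\hgt(g(\zeta))+2\delta^2\hgt(\zeta)+2\log D$ to the sum in \eqref{radii}. This proves \eqref{radii}.

\medskip\noindent\emph{Step 3: reduction to one sheet.}
For each $x\in\Sigma$, all but $h^c$ primes $\mf{q}$ of $K$ have the following properties: $\mf{q}\nmid p$, the point $z(x)$ is $\mf{q}$-integral, and $g(z(x))$ is a $\mf{q}$-unit. By the prime ideal theorem, one such prime has $N\mf{q}\leq h^c$. For this prime $r_{\mf{q}}=1$, so $Y$ splits over the residue polydisc of $z(x)$.

Partition $\Sigma$ according to $\mf{q}$, the residue polydisc, and the sheet containing $x$. There are at most $h^c$ parts. It is enough to treat one part and then multiply the resulting polynomials. So we assume that $\Sigma$ lies on one sheet. Fix $x_0\in\Sigma$, and put $\lambda:=(\log N\mf{q})/[K:\QQ]$.

\medskip\noindent\emph{Step 4: an auxiliary function.}
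From now on $A_k$ denotes the space of sections defined over $K$. Choose a basis $\theta_1,\dots,\theta_D$ of $K(Y)$ over $K(z)$ consisting of elements integral over $\mc{O}_K[z]$. They lie in some $A_{k_1}$. Since $Y$ is wide, there are $k_0\geq1$ and a non-zero $\phi_0\in A_{k_0}$ that vanishes to order at least $\tau_0k_0$ at $x_0$.

We keep all these data, and $h$, fixed. We let $k$ tend to infinity through multiples of $2k_0$. Terms written $o(\cdot)$ may depend on the fixed data. Put $t:=\tau_0k/2$ and $\eta:=2^{-m-1}$.

Let $E_k\subset A_{k+k_1}$ be the space with basis $z^\beta\theta_i$, where $|\beta|\leq k$. Both $\dim E_k$ and $\dim A_k$ are asymptotic to $Dk^m/m!$. So $E_k$ has codimension $o(k^m)$ in $A_{k+k_1}$. The elements of the subspace $\phi_0^{k/(2k_0)}A_{k/2}$ of $A_k$ vanish to order at least $t$ at $x_0$. Therefore, for large $k$, the map sending an element of $E_k$ to its Taylor coefficients of order less than $t$ at $x_0$ has rank at most $(1-\eta)\dim E_k$.

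An $\mc{O}_K$-linear combination of the $z^\beta\theta_i$ is bounded by $1$ on our $\mf{q}$-adic sheet, so its Taylor coefficients at $x_0$ are $\mf{q}$-integral elements of $K$. The vector of its coefficients of order less than $t$ thus takes at most $(N\mf{q})^{t(1-\eta)\dim E_k}$ values modulo $\mf{q}^t$. By the pigeonhole principle, there is a non-zero combination $\phi$ such that
\begin{itemize}
\item its Taylor coefficients of order less than $t$ at $x_0$ are divisible by $\mf{q}^t$;
\item the coordinates of its coefficients, in a fixed $\ZZ$-basis of $\mc{O}_K$, have absolute value at most $\exp(t(1-\eta)\lambda)$.
\end{itemize}

\medskip\noindent\emph{Step 5: vanishing on $\Sigma$.}
Let $x\in\Sigma$ and $\zeta:=z(x)$. Suppose $\xi:=(\partial^\beta\phi)(x)/\beta!$ is non-zero. Since $\zeta\equiv z(x_0)\pmod{\mf{q}}$, the Taylor series at $x_0$ shows that $\xi$ has valuation at least $t-|\beta|$ at $\mf{q}$.

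At any other place $v$, Cauchy's inequality bounds $|\xi|_v$ by $r_v^{-|\beta|}$ times the supremum of $|\phi|_v$ on the sheet through $x$ from Step 2. The integral equations of the $\theta_i$ bound this supremum by
$$\max(1,|\zeta|_v)^{k+k_2}$$
if $v$ is finite, where $k_2$ is independent of $k$ and $v$. If $v$ is archimedean, they bound it by
$$\exp\big(t(1-\eta)\lambda+o(k)\big)\,\big(2\max(1,|\zeta|_v)\big)^k.$$
The product formula and \eqref{radii} now give
$$0\leq-(t-|\beta|)\lambda+t(1-\eta)\lambda+3hk+|\beta|h^c+o(k).$$
By the choice of $\tau_0$, we have $\eta t\lambda\geq8hk\log2>5hk$. Hence $|\beta|\geq k/h^c$ for large $k$. Since $\Sigma$ is finite, we can fix one $k$ for which $\phi$ vanishes to order at least $k/h^c$ at every point of $\Sigma$.

The norm of $\phi$ from $K(Y)$ to $K(z)$ is a non-zero polynomial of degree at most $D(k+k_1)\leq2Dk$. It vanishes to order at least $k/h^c$ on $z(\Sigma)$, because $Y$ is finite \'etale above these points. By the Waldschmidt--Skoda inequality, a non-zero polynomial in $z$ of degree at most $2mDh^c$ vanishes on $z(\Sigma)$. By linear algebra it can be taken to have coefficients in $K$. It does not vanish on $V$, since $z$ is dominant.
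\end{proof}

\subsection{Proof of Theorem \ref{tower}(1)}
We consider only triples $(V,Y,\Sigma)$ for which $\varrho_x$ is unramified outside $S$ at every point $x$ of the image of $\Sigma$. We prove the following statement by induction on $m$, for all $a$ at once.

\medskip
$(*)$ \emph{If $\dim V\leq m$ and $\deg Y\leq h^a$, then the image of $\Sigma$ is covered by at most $h^c\big(p^mP(Y,\Sigma)\big)^s$ geometrically irreducible closed $K$-subvarieties $W$ of degree at most $h^c$ with $\Gamma_W$ finite.}
\medskip

Part (1) follows, with $C=p\tau/h$, by applying $(*)$ to the trivial covers of the subvarieties given by Lemma \ref{strata}.

If $\Gamma_V$ is finite, we take $W=V$. This includes the case $m=0$. So assume that $\dim V=m\geq1$ and $\Gamma_V$ is infinite. If $Y$ is wide, then $(*)$ follows from Lemmas \ref{wide} and \ref{cut} and the induction hypothesis. Assume that $Y$ is not wide.

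\medskip\noindent\emph{The first wide level.}
Let $\Pi_Y$ and $\Gamma_0$ be the images in $\Pi$ of $\pi_1(Y)$ and $\pi_1(Y_{\ol{K}})$. Then $\Gamma_0$ is an infinite closed normal subgroup of the pro-$p$ group $\Pi_Y$. So there is a chain $\Gamma_0\supset\Gamma_1\supset\cdots$ of closed normal subgroups of $\Pi_Y$ with $[\Gamma_0:\Gamma_i]=p^i$. Let $\Delta_i\subset\pi_1(Y_{\ol{K}})$ be the preimage of $\Gamma_i$. It is normal in $\pi_1(Y)$. Let $Y_i\ra Y_{\ol{K}}$ be the corresponding cover.

By Lemma \ref{narrow}, $Y_i$ is wide for large $i$. Let $n\geq1$ be the least index for which $Y_n$ is wide. Apply Lemma \ref{narrow} to $Y_{n-1}$. It gives $\deg Y_n\leq p\tau^m$, together with a polynomial $G$.

Consider first the points of $\Sigma$ at which $G$ vanishes. By Lemma \ref{cut}, applied on $Y$, and the induction hypothesis, they are covered by $h^c(p^{m-1}P(Y,\Sigma))^s$ subvarieties of the required kind. We may therefore assume that $G$ vanishes at no point of $\Sigma$.

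\medskip\noindent\emph{The twists.}
For $x\in\Sigma$, choose a section $\sigma_x:G_K\ra\pi_1(Y)$ attached to $x$. The open subgroup $\Delta_n\sigma_x(G_K)$ defines a finite \'etale cover $Y'\ra Y$ over $K$. It becomes isomorphic to $Y_n\ra Y_{\ol{K}}$ over $\ol{K}$, and it has a $K$-point above $x$. This subgroup depends only on the homomorphism
$$\varrho\circ\sigma_x:G_K\ra\Pi_Y/\Gamma_n.$$
These homomorphisms factor through $\mc{G}_S$, which has $s$ generators, and they all agree modulo $\Gamma_0$. Hence at most $p^{ns}$ covers $Y'$ occur. For each of them, let $\Sigma'\subset Y'(K)$ consist of lifts of the corresponding points of $\Sigma$.

Let $W\subset Y'_{\ol{K}}$ be irreducible and closed, and suppose it meets $\Sigma'$. Its image in $Y_{n-1}$ has the same dimension and no larger degree, and $G$ is not identically zero on it. By \eqref{degree inequality},
$$P(Y',\Sigma')\leq\frac{\tau^m}{\deg Y_{n-1}}=p^{1-n}\frac{\tau^m}{\deg Y}\leq p^{1-n}P(Y,\Sigma).$$

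Each $Y'$ is wide and has degree at most $h^{m+1}$. Apply Lemmas \ref{wide} and \ref{cut} and the induction hypothesis to each triple $(V,Y',\Sigma')$. The total number of subvarieties is at most
$$p^{ns}\cdot h^c\big(p^{m-1}\cdot p^{1-n}P(Y,\Sigma)\big)^s=h^c\big(p^mP(Y,\Sigma)\big)^s.$$
None of the exponents $c$ depends on $s$. This proves $(*)$. \qed

\subsection{Proof of Theorem \ref{tower}(2)}\label{part two}
We use induction on $\dim V$, again for all $a$ at once. By Lemma \ref{strata}, we may assume that $V$ is defined over $K$ and that $\emptyset\neq\Sigma\subset V^{\sm}(K)$. We may also assume that $\Gamma_V$ is not virtually unipotent. It is enough to find a polynomial of degree at most $h^c$ that vanishes on $\Sigma$ but not on $V$. The induction hypothesis then applies to the components of the hypersurface section.

Fix $x_0\in\Sigma$. Let $\Pi'\subset\Pi\times\Pi$ be the image of $\pi_1(V^{\sm})$ under the pair of homomorphisms consisting of $\varrho$ and the composite
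$$\pi_1(V^{\sm})\ra G_K\xrightarrow{\ \varrho_{x_0}\ }\Pi.$$
The geometric fundamental group has image $\Gamma_V\times1$. For $x\in\Sigma$, let $\Pi_x\subset\Pi'$ be the image of a section attached to $x$. Then $\Pi_x\cdot(\Gamma_V\times1)=\Pi'$.

If $\varrho_{x_0}(\sigma)=1$, then every power of $\varrho_x(\sigma)$ has trace $r$, so $\varrho_x(\sigma)$ is unipotent. Thus $\Pi_x\cap(\Gamma_V\times1)$ is unipotent, and so has infinite index in $\Gamma_V\times1$. Hence $\Pi_x$ has infinite index in $\Pi'$.

Let $n$ be the least integer with $p^n>\tau^d$. Since $\Pi'$ is pro-$p$, the group $\Pi_x$ lies in an open subgroup of index exactly $p^n$. This subgroup defines a $K$-cover $Y$ of $V$ to which $x$ lifts, with $\tau^d<\deg Y\leq h^c$. By Lemma \ref{narrow}, $Y$ is wide.

It remains to count these subgroups. Every closed subgroup of $\Pi'$ is topologically generated by $6r^2$ elements. Indeed, its intersection with the congruence subgroup of level $p^2$ in $\GL_r(\ZZ_p)^2$ is generated by $2r^2$ elements \cite[Theorem 5.2]{DDMS}, and the quotient is a $p$-group of order at most $p^{4r^2}$. So every open subgroup of $\Pi'$ has at most $p^{6r^2}$ open subgroups of index $p$. A subgroup of index $p^n$ is reached in $n$ steps of index $p$. Therefore at most $p^{6r^2n}\leq h^c$ covers $Y$ occur.

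Apply Lemma \ref{wide} to each of them. The product of the resulting polynomials has degree at most $h^c$, and it vanishes on $\Sigma$ but not on $V$. \qed

\end{document}
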